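\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\G{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\Cal{{\rm Cal}}
\def\Ru{{\rm Ru}}
\def\Ker{{\rm Ker}}

\begin{document}
\title[Topological invariance of quasi-morphisms]
{Quasi-morphisms on the group of area-preserving diffeomorphisms of the $2$-disk are topological invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary homogeneous quasi-morphisms on the group of area-preserving diffeomorphisms of the $2$-disk. Up to a homomorphism and a multiple of the Ruelle invariant, each of them is shown to be a limit of Gambaudo--Ghys averages of $C^0$-continuous quasi-morphisms on groups of homeomorphisms with marked points. Consequently every homogeneous quasi-morphism is invariant under conjugation by area-preserving homeomorphisms, and extends to $C^1$-diffeomorphisms. The proof rests on a characterization of the Ruelle invariant by the smallness of its defect on sets of small area.
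\end{abstract}

\maketitle

\section{Introduction}

A real function $\phi$ on a group $G$ is a {\it quasi-morphism} if its {\it defect}
\[ D(\phi)=\sup_{g,h\in G}|\phi(gh)-\phi(g)-\phi(h)| \]
is finite. It is {\it homogeneous} if $\phi(g^p)=p\,\phi(g)$ for all $g\in G$ and $p\in\Z$. Every quasi-morphism $\phi$ lies within $D(\phi)$ of a unique homogeneous one, its {\it homogenization}, whose defect is at most $2D(\phi)$. We write $Q(G)$ for the space of homogeneous quasi-morphisms on $G$.

Let $\G={\rm Diff}^\infty_\Omega(D^2,\partial D^2)$ be the group of area-preserving $C^\infty$-diffeomorphisms of the disk which are the identity near the boundary. The space $Q(\G)$ has two classical elements. One is the Calabi homomorphism $\Cal$, whose kernel is the commutator subgroup \cite{banyaga}. The other is the Ruelle invariant $\Ru$ \cite{ruelle}, the homogenization of
\[ g\mapsto\int_{D^2}{\rm rot}\bigl(\widetilde{dg}(z)\bigr)\,dz . \]
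Here $\widetilde{dg}$ is the lift of the derivative to the universal cover of $SL_2(\R)$ which is trivial near the boundary, and ${\rm rot}$ is the translation number. Gambaudo and Ghys \cite{gg97} proved that $\Cal$ and $\Ru$ are invariant under conjugation by area-preserving homeomorphisms.

Entov and Polterovich \cite{ep} and Gambaudo and Ghys \cite{gg04} showed that $Q(\G)$ is infinite dimensional. The method of \cite{gg04}, in the general form of Brandenbursky \cite{br11}, averages a quasi-morphism on the braid group $B_n$ over the braids traced by $n$ points. No information is lost in this process.

\begin{theorem}[Ishida \cite{ishida}]\label{ishida}
The resulting linear map $Q(B_n)\to Q(\G)$ is injective.
\end{theorem}

Many further quasi-morphisms on such groups have been found, some of them $C^0$-continuous \cite{epp,bm,cghmss,br26b}, and the construction has been carried to bounded cohomology of every degree \cite{br26a}. These results concern particular families. In this paper we ask what an {\it arbitrary} element of $Q(\G)$ can be.

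Let $\HH$ be the group of area-preserving homeomorphisms of $D^2$ which are the identity near the boundary, with the uniform topology. Fix a set $X$ of $n$ interior points, and let $\HH_n\subset\HH$ be the subgroup preserving $X$. Its mapping class group is $B_n$. We call an element of $\HH_n$ {\it elementary} if it is supported in an open disk containing at most one point of $X$. We call $\theta\in Q(\HH_n)$ {\it admissible} if it is continuous and vanishes on elementary elements. Every element of $Q(B_n)$ is an example. In Section \ref{construction} we show that the average of Gambaudo and Ghys defines $\Gamma_n(\theta)\in Q(\G)$ for every admissible $\theta$. Our main theorem says that these averages and the two classical invariants account for all of $Q(\G)$.

\begin{theorem}\label{main}
For every $\phi\in Q(\G)$ there are admissible $\phi_n\in Q(\HH_n)$, $n\geq2$, with $D(\phi_n)\leq D(\phi)$, and a bounded sequence of real numbers $\kappa_n$, such that
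\[ \phi(g)=\lim_{n\to\infty}\bigl(\Gamma_n(\phi_n)(g)+\kappa_n\Ru(g)\bigr)\qquad\text{for all }g\in\Ker(\Cal). \]
\end{theorem}

As a consequence, the invariance theorem of \cite{gg97} holds for all quasi-morphisms, with no continuity assumption.

\begin{theorem}\label{top}
Let $g\in\G$ and $f\in\HH$, and suppose that $fgf^{-1}$ is smooth. Then $\phi(fgf^{-1})=\phi(g)$ for every $\phi\in Q(\G)$.
\end{theorem}

By Bavard duality \cite{bavard}, the stable commutator length of the smooth group $\G$ is therefore a topological invariant. It is noted in \cite{ishida} that the quasi-morphisms of Theorem \ref{ishida} are defined in class $C^1$. This too turns out to be general.

\begin{cor}\label{c1}
Every element of $Q(\G)$ extends to a homogeneous quasi-morphism on the group of $C^1$-diffeomorphisms in $\HH$.
\end{cor}

The Ruelle invariant enters through the following uniqueness theorem. For an open set $U$, let $\G(U)$ consist of the elements of $\G$ with compact support in $U$. We call $\psi\in Q(\G)$ {\it local} if its defect on $\G(U)$ tends to $0$ uniformly as the area of $U$ tends to $0$. The set $U$ need not be simply connected.

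\begin{theorem}\label{local}
An element of $Q(\G)$ is local if and only if it is the sum of a homomorphism and a multiple of $\Ru$.
\end{theorem}

Ishida proved Theorem \ref{ishida} by testing on diffeomorphisms which braid $n$ disks filling almost all of the area. We use the same test to define $\phi_n$ from $\phi$. We then show that the difference between $\phi$ and the limit of the averages is local, and apply Theorem \ref{local}. We do not know whether the $\phi_n$ can always be chosen to factor through the discrete groups $B_n$; see Remark \ref{open}.

\section{Gambaudo and Ghys' construction and topological invariance}\label{construction}

In this section we define $\Gamma_n$ and deduce Theorem \ref{top} and Corollary \ref{c1} from Theorem \ref{main}.

We identify the interior of $D^2$ with the square $I=(0,1)^2$, with coordinates $(\xi,\eta)$ and area form $\omega=d\xi\wedge d\eta$. All maps preserve orientation. A {\it disk} is an open subset of $I$ diffeomorphic to $\R^2$. The following standard facts will be used throughout.

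\begin{enumerate}
\item[(a)] Let $V$ be open and connected, and let $Z\subset V$ be closed with $V\setminus Z$ connected. A compactly supported diffeomorphism of $V$ which preserves area near $Z$ agrees near $Z$ with an element of $\G(V)$ \cite{moser}. In particular, an area-preserving embedding of finitely many disjoint closed disks extends to an element of $\G$. Hence elements of $Q(\G)$ are invariant under conjugation by all area-preserving diffeomorphisms of $I$.
\item[(b)] For a disk $V$, the group $\G(V)$ is connected \cite{smale,moser}. For any connected open $V$, a diffeomorphism generated by a Hamiltonian with compact support in $V$ is a product of elements supported in disks of $V$. It is a product of commutators of $\G(V)$ if its Calabi invariant vanishes \cite{banyaga}.
\item[(c)] A homogeneous quasi-morphism is invariant under conjugation and additive on commuting elements. Its defect is its supremum on commutators \cite{bavard}.
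\item[(d)] A sequence in $Q(G)$ with bounded defects becomes pointwise bounded after homomorphisms are subtracted: make it vanish on elements forming a basis of $H_1(G;{\mathbb Q})$. It then has a limit along any ultrafilter.
\end{enumerate}

Part (i) of the next lemma is the argument with commuting copies of \cite{kotschick,bip}. For the argument in (iii), compare \cite{epp}.

\begin{lemma}\label{basic}
Let $\phi\in Q(\G)$.
\begin{enumerate}
\item[(i)] If $V$ is a disk of area $v$, the defect of $\phi$ on $\G(V)$ is at most $2vD(\phi)$.
\item[(ii)] For every compact $Z\subset I$ there is $C_0$ such that each element of $\Ker(\Cal)$ supported in $Z$ and sufficiently $C^\infty$-close to the identity is a product of $C_0$ commutators.
\item[(iii)] After a homomorphism is subtracted, $\phi$ is $C^\infty$-continuous on the elements supported in any given compact set.
\end{enumerate}
\end{lemma}

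\begin{proof}
(i) Two elements of $\G(V)$ are supported in a closed disk which has $\lfloor1/v\rfloor$ disjoint images under $\G$. Taking products of the corresponding conjugates multiplies $\phi(gh)-\phi(g)-\phi(h)$ by $\lfloor1/v\rfloor\geq1/(2v)$.

(ii) The elements of $\Ker(\Cal)$ supported in $Z$ form a Polish group. By (b) it is the union over $m$ of the analytic sets of products of $m$ commutators. One of these sets is non-meagre, and Pettis' theorem \cite{kechris} gives the claim.

(iii) Choose a flow $\zeta^t$ with $\Cal(\zeta^t)=t$, and subtract $g\mapsto\phi(\zeta^{\Cal(g)})$. By (ii), $|\phi|$ is now bounded by some $C$ near the identity. If $g'$ is so close to $g$ that $g^{-N}g'^N$ is near the identity, then $|\phi(g')-\phi(g)|\leq(C+D(\phi))/N$.
\end{proof}

Take $X=\{x_1,\dots,x_n\}$ on a horizontal line, numbered from the left. Let $e_i$ be the vertical segment from $x_i$ down to a point $p_i$ of the bottom edge of $I$. Let $\G_n\subset\G\cap\HH_n$ consist of the elements which are translations near each point of $X$. By the smoothing theorem for area-preserving homeomorphisms \cite{oh,sikorav} and (a), $\G_n$ is dense in $\HH_n$. If an element of $\HH_n$ is supported in a disk, its approximations can be taken with supports in one compact subset of that disk.

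\begin{lemma}\label{arcs}
Let $V_1,\dots,V_n$ be disjoint disks, and let $k\in\HH_n$ satisfy $e_i\cup k(e_i)\subset V_i$ for all $i$. If $k\in\G_n$, then $k=s_1\cdots s_ns_0$, where the $s_i\in\G_n$ are elementary and $s_1,\dots,s_n$ commute. In general, $|\theta(k)|\leq D(\theta)$ for every admissible $\theta$.
\end{lemma}

\begin{proof}
Let $k\in\G_n$. The arcs $e_i$ and $k(e_i)$ are proper rays in $V_i$ which agree near both ends. By (a) there is $s_i\in\G(V_i)$ equal to $k$ near $e_i$. The remaining factor $s_0$ is supported in the disk $I\setminus\bigcup e_i$. This gives the bound for $k\in\G_n$, and the general case follows by approximation.
\end{proof}

A {\it configuration} is a subset $x$ of $I$ with $n$ elements. We give the space of configurations the probability measure induced by $\omega$. A {\it spine} at $x$ is a family of disjoint smooth arcs joining the points of $x$ to $p_1,\dots,p_n$, each running vertically downwards near both of its ends. By (a), every spine is the image of $\{e_i\}$ under some $t\in\G$ which is a translation near $X$. We call such a $t$ a {\it chart} of the spine. A spine is {\it descending} if its arcs are graphs over the $\eta$-axis.

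\begin{lemma}\label{descending}
For each admissible $\theta$ there is a constant $C$ with the following property. If the points of $x$ have distinct heights, and $t,t'$ are charts of descending spines at $x$, then $|\theta(t^{-1}t')|\leq C$.
\end{lemma}

\begin{proof}
For spines $T,T'$ at the same configuration, put $B(T,T')=\theta(t^{-1}t')$. By Lemma \ref{arcs}, this is independent of the charts up to a bounded error. Also $B(T,T')+B(T',T'')-B(T,T'')$ is bounded. If $T$ and $T'$ differ in only one arc, then $B(T,T')$ is bounded. Indeed, the complement of the common arcs is a disk with one marked point, and an element supported in it carries $T$ to $T'$.

Suppose that $T,T'$ are descending and join the points of $x$ to the same ends. Write the arcs ending at $p_j$ as graphs of functions $a_j$ and $a_j'$ of $\eta$. For $i<j$ we have $a_i<a_j$ and $a_i'<a_j'$ wherever both sides are defined. Replace $a_j$ by a smoothing of $\min(a_j,a_j')$ for $j=1,\dots,n$ in turn, and then by $a'_j$ for $j=n,\dots,1$. The arcs stay disjoint at each step, so $B(T,T')$ is bounded.

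It remains to compare the $n!$ ways of assigning ends. Fix a configuration $x^1$ on the line $\xi=1/2$, and let $J$ be the segment from its highest point to the bottom edge. By the preceding paragraph, $B$ is bounded on descending spines at $x^1$. By (a) there is $g\in\G$ which carries $x^1$ to $x$, is a translation near $x^1$, is the identity on a strip along the bottom edge, and near $J$ has the form
\[ (\tfrac12+\xi,\eta)\mapsto\bigl(c(\eta)+\xi/b'(\eta),\,b(\eta)\bigr),\qquad b'>0. \]
Every assignment of ends is realized by a descending spine at $x^1$ inside the union of the strip and a thin neighborhood of $J$. The images of these spines under $g$ are descending, and $g$ preserves $B$.
\end{proof}

For almost every $x$ choose, measurably, a chart $t_x$ of a descending spine at $x$. For $h\in\HH$ and admissible $\theta$, put
\[ \gamma(h;x)=t_{hx}^{-1}\,h\,t_x\in\HH_n,\qquad F_h(x)=\theta(\gamma(h;x)). \]
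The functions $F_h$ are measurable, and
\begin{equation}\label{quasi}
|F_{hh'}(x)-F_h(h'x)-F_{h'}(x)|\leq D(\theta).
\end{equation}

\begin{prop}\label{bounded}
If $h\in\HH$ is a $C^1$-diffeomorphism, then $F_h$ is essentially bounded.
\end{prop}

\begin{proof}
By Zehnder's smoothing theorem \cite{zehnder} and (b), $h$ is a product of elements $C^1$-close to the identity. By (\ref{quasi}) we may assume that $h$ is such an element. For almost every $x$ there is a descending spine $T$ at $x$ which is vertical outside a bottom strip on which $h$ is the identity. The arcs of $h(T)$ are disjoint graphs over the $\eta$-axis. Enclose them in disjoint disks, and choose a descending spine $T'$ at $hx$ inside these disks. Let $t,t'$ be charts of $T,T'$. Lemma \ref{arcs} bounds $\theta(t'^{-1}ht)$, and Lemma \ref{descending} bounds $\theta(t_x^{-1}t)$ and $\theta(t_{hx}^{-1}t')$.
\end{proof}

Thus $\hat\Gamma_n(\theta)(h)=\int F_h(x)\,dx$ is a quasi-morphism of defect at most $D(\theta)$ on the group of $C^1$-diffeomorphisms in $\HH$. We define $\Gamma_n(\theta)$ to be its homogenization. When $\theta$ comes from $B_n$, this is the construction in Theorem \ref{ishida}, up to normalization of the measure.

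\begin{proof}[Proof of Theorem \ref{top}, assuming Theorem \ref{main}]
Put $g'=fgf^{-1}$ and let $\theta$ be admissible. Since $g'^Nf=fg^N$, (\ref{quasi}) gives
\[ \bigl|F_{g'^N}(fx)-F_{g^N}(x)-\bigl(F_f(g^Nx)-F_f(x)\bigr)\bigr|\leq2D(\theta). \]
By Proposition \ref{bounded}, the function $F_f\circ g^N-F_f$ is bounded. Its integral is therefore $0$: truncate $F_f$ at the levels $\pm m$, and let $m\to\infty$ using dominated convergence. It follows that $\Gamma_n(\theta)(g')=\Gamma_n(\theta)(g)$.

By \cite{gg97} we also have $\Cal(g')=\Cal(g)$ and $\Ru(g')=\Ru(g)$. Hence $h_N=g'^Ng^{-N}$ lies in $\Ker(\Cal)$, and
\[ |\Gamma_n(\phi_n)(h_N)|\leq2D(\phi),\qquad|\Ru(h_N)|\leq D(\Ru). \]
By Theorem \ref{main}, $\phi(h_N)$ is bounded in $N$. Thus $\phi(g')=\phi(g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}, assuming Theorem \ref{main}]
The quasi-morphisms $\Gamma_n(\phi_n)+\kappa_n\Ru$ are defined on the $C^1$ group and have bounded defects. A limit as in (d) agrees with $\phi$ on $[\G,\G]$. By (c), its difference from $\phi$ on $\G$ is a homomorphism, hence an additive function of $\Cal$. Finally, $\Cal$ extends to the $C^1$ group \cite{gg97}.
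\end{proof}

\section{Characterization of the Ruelle invariant}\label{ruelle}

In this section we prove Theorem \ref{local}.

The Ruelle invariant is local. Indeed, for $g,h\in\G(U)$ the lifted derivatives are central outside $U$, so there the integrand defining $\Ru$ is exactly additive. Also, $\Ru$ is not a homomorphism. If $g$ rotates the circle enclosing area $s$ by the angle $\vartheta(s)$, then $\Ru(g)$ and $\Cal(g)$ are non-zero constant multiples of $\int\vartheta\,ds$ and $\int s\vartheta\,ds$.

Now let $\psi$ be local. Put $D=D(\psi)$ and $c(g,h)=\psi(gh)-\psi(g)-\psi(h)$. We will extend $c$ to a group of discontinuous maps and compute it there.

Consider the group of area-preserving diffeomorphisms between open subsets of $I$ of full measure, two being identified if they agree on such a subset. Let $|f|$ be the area of the complement of the largest open set on which $f$ is the identity. Then $|f^{-1}g|$ is a bi-invariant metric. For $g\in\G$, the number $|g|$ is the area of the support. Let $\A$ be the subgroup of locally affine maps, and let $\A_0\subset\A$ consist of those whose derivatives preserve the horizontal direction. By (a), applied to finitely many disjoint closed squares, $\A$ lies in the closure of $\G$. We also use the following fact, proved by cutting into dyadic squares.

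\begin{enumerate}
\item[(e)] Let $O,O'$ be open sets of the same finite area, and let $A\in SL_2(\R)$. There is a diffeomorphism with derivative $A$ between open subsets of full measure of $O$ and $O'$.
\end{enumerate}

\begin{lemma}\label{uniform}
The function $c$ is uniformly continuous on $\G\times\G$.
\end{lemma}

\begin{proof}
Let $d(a)$ be the supremum of the defects of $\psi$ on the groups $\G(U)$ with $U$ of area less than $a$. Let $|k|<a$. We have
\[ (gk)^N=(gkg^{-1})(g^2kg^{-2})\cdots(g^Nkg^{-N})\,g^N, \]
and the $N$ conjugates of $k$ are supported in an open set of area less than $Na$. Hence $|c(g,k)|\leq D/N+d(Na)$. So $c(g,k)\to0$ as $|k|\to0$, uniformly in $g$. Since $(gk)(hl)=gh\,(h^{-1}kh)\,l$, we get $c(gk,hl)-c(g,h)\to0$ uniformly as $|k|,|l|\to0$.
\end{proof}

Thus $c$ induces a bounded continuous $2$-cocycle $\bar c$ on $\A$, which satisfies $\bar c(f^p,f^q)=0$ for all $p,q\in\Z$.

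\begin{lemma}\label{solvable}
The cocycle $\bar c$ vanishes on $\A_0\times\A_0$.
\end{lemma}

\begin{proof}
On a finite subgroup, $\bar c$ is the coboundary of a function. This function is homogeneous, hence zero. So it suffices to approximate given $f_1,f_2\in\A_0$ by elements of one finite subgroup of $\A$.

The affine pieces of $f_1,f_2$ generate a countable solvable group $\Lambda$, which acts essentially freely on $\R^2$. Its orbit relation on $I$ is hyperfinite \cite{cfw}. Hence, for any $a>0$, there is a measurable subrelation with finite classes which contains $(z,f_1z)$ and $(z,f_2z)$ for all $z$ outside a set of area less than $a$.

Split a transversal into countably many sets $Y$ with two properties. First, the classes meeting $Y$ are $\{\lambda_1z,\dots,\lambda_mz\}$, $z\in Y$, for fixed $\lambda_l\in\Lambda$. Second, each $f_i$ is given by a single element of $\Lambda$ on each floor $\lambda_lY$. Keep finitely many of these sets and replace them by compact subsets, so that the floors lie in the domains of the $f_i$ and still cover area greater than $1-a$.

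The floors are now disjoint compact sets. Take the open squares of a fine grid whose closures meet one of the sets $Y$, and their images under the corresponding $\lambda_l$. These are disjoint parallelograms in $I$, all parametrized by one square. Their permutations form a finite subgroup of $\A$. Apart from parallelograms of total area less than $2a$, the map $f_i$ takes each parallelogram to another one, respecting the parametrizations. Extending this partial injection to a permutation gives an element within $3a$ of $f_i$.
\end{proof}

The next argument follows the familiar computation of bounded cohomology from triples of points on the circle. For the use of generic tuples, compare \cite{mn}.

\begin{prop}\label{kappa}
There is a linear functional $\kappa$ on the space of local quasi-morphisms such that $\kappa(\psi)=0$ implies $\bar c=0$.
\end{prop}

\begin{proof}
Let $\E$ be the group of sequences $(g_j)$ in $\G$ which converge to an element of $\A$. It maps onto $\A$. Let $\bar\psi((g_j))$ be the class of $(\psi(g_j))$ in the vector space of real sequences modulo null sequences. We regard $\R$ as the subspace of convergent sequences. Then $\bar\psi$ is homogeneous and invariant under conjugation, and its coboundary is the real cocycle $\bar c$.

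The group $\E$ acts, through $\A$, on line fields which are defined and locally constant on open sets of full measure. Call a tuple of line fields {\it generic} if its members are pairwise distinct almost everywhere. For any finite set of fields there is a field forming a generic pair with each of them. By (e), the action is transitive on fields and on generic pairs. The orbit of a generic triple is determined by the area $p\in[0,1]$ of the set where its three lines are in positive cyclic order.

Let $L$ be the horizontal field and $\E_0$ its stabilizer. By Lemma \ref{solvable}, $\bar\psi$ is a homomorphism on $\E_0$. Fix $\sigma\in\E$ converging to the rotation of $I$ by $\pi/2$. If $(L,gL)$ is generic, we can write $g=s\sigma s'$ with $s,s'\in\E_0$. Put
\[ b(g)=\bar\psi(s)+\bar\psi(\sigma)+\bar\psi(s'). \]
This is well defined, because $s\sigma s'=\sigma$ implies that $s$ is conjugate to $s'^{-1}$. Since $\sigma^2\in\E_0$, we have $b(g^{-1})=-b(g)$. Moreover, $b(g)-\bar\psi(g)$ is a real number of absolute value at most $2D$.

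If $(g_0L,g_1L,g_2L)$ is generic, consider
\[ b(g_0^{-1}g_1)+b(g_1^{-1}g_2)+b(g_2^{-1}g_0). \]
This is a real number of absolute value at most $8D$. It does not change when the $g_i$ are multiplied on the right by elements of $\E_0$, or on the left by a common element. Hence it is a function $\tau(p)$ of the orbit of the triple. It is alternating, so $\tau(1-p)=-\tau(p)$.

Choose four fields whose cyclic order is $(0,1,3,2)$ on a set of area $p$, is $(0,2,1,3)$ on a set of area $q$, and is $(0,3,2,1)$ elsewhere. The triples $123$, $023$, $013$, $012$ have invariants $0$, $q$, $p+q$, $p$. The cocycle identity gives
\[ \tau(0)-\tau(q)+\tau(p+q)-\tau(p)=0. \]
As $\tau$ is bounded, it is affine. So $\tau(p)=\kappa(\psi)(2p-1)$, where $\kappa(\psi)=\tau(1)$ is linear in $\psi$.

Suppose that $\kappa(\psi)=0$. For $g\in\E$, choose $k\in\E$ such that $kL$ forms a generic pair with each of $L$ and $gL$. Put $\lambda(g)=b(k^{-1}g)-b(k^{-1})$. Since $\tau=0$, two choices $k,k'$ give the same value if $(kL,k'L)$ is generic. Any two choices can be compared through a third, so $\lambda$ is well defined. Using $k$ for $g$ and $gg'$, and $g^{-1}k$ for $g'$, we get $\lambda(gg')=\lambda(g)+\lambda(g')$. The difference $\bar\psi-\lambda$ is real, bounded and homogeneous, so it is zero. Hence $\bar c=0$.
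\end{proof}

\begin{lemma}\label{affine}
If $\bar c=0$, then $\psi$ is a homomorphism.
\end{lemma}

\begin{proof}
By (c), it suffices to bound $\psi$ on $[\G,\G]$. For a tuple ${\bf h}=(h_1,\dots,h_{2K})$ write $w({\bf h})=[h_1,h_2]\cdots[h_{2K-1},h_{2K}]$. The values of $\psi$ on the letters of $w$ cancel in pairs. So $\psi(w({\bf h}))$ is a sum of values of $c$, each on an initial subword and the following letter. By Lemma \ref{uniform} and the hypothesis, there is $a>0$, depending on $K$, with the following property: $|\psi(w({\bf h}'))|\leq1$ whenever each $h'_i\in\G$ is within $a$ of an element of $\A$.

Fix ${\bf h}$, and divide $I$ into squares of side $\delta$. Let $A$ be the affine map tangent to $h_i$ at the center of one square $P$, and put $e=h_i^{-1}A$. In coordinates centered in $P$ and rescaled by $1/\delta$, the velocity field of the isotopy $z\mapsto e(tz)/t$ is $O(\delta)$ in every $C^k$-norm. Cut off its Hamiltonian by a fixed function. For small $\delta$ we obtain a diffeomorphism supported in $P$ and equal to $e$ on a concentric square of relative area greater than $1-a$. Let $q_i$ be the product of these over all $P$. Then $h_i'=h_iq_i$ is affine on squares of total area greater than $1-a$. By (e) it is within $a$ of $\A$, so $|\psi(w({\bf h}'))|\leq1$.

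As $\delta\to0$, each $q_i$ is generated by a Hamiltonian with support in a fixed compact set and with $k$-th derivatives $O(\delta^{3-k})$ for all $k\geq0$. This property is preserved by products, inverses and conjugation by fixed elements. So it holds for $u=w({\bf h}')w({\bf h})^{-1}$, with some Hamiltonian $H$.

Take the four grids of mesh $2\delta$ contained in the $\delta$-grid. Take a partition of unity $\chi_1,\dots,\chi_4$ with $k$-th derivatives $O(\delta^{-k})$, where $\chi_j$ is supported in the concentric squares of side $3\delta/2$ of the $j$-th grid. Let $u_j$ be the time-one map of $(\chi_1+\dots+\chi_j)H$, with $u_0=1$ and $u_4=u$. Then $u_{j-1}^{-1}u_j$ is a product of pieces, one in each square of the $j$-th grid. After rescaling, the pieces are supported in a fixed compact subset of the square and tend uniformly to the identity in $C^\infty$.

In each square $P$ let $\zeta_P^t$ be a rescaled copy of one fixed flow with non-zero Calabi invariant. By Lemma \ref{basic}(ii), for small $\delta$ the piece in $P$ is $\zeta_P^{t_P}$ times a product of $C_0$ commutators of $\G(P)$, where $C_0$ is absolute. Commutators in disjoint squares multiply to a single commutator. Hence
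\[ \Bigl|\psi(u)-\sum_P\psi(\zeta_P^{t_P})\Bigr|\leq(8C_0+3)D. \]
The flows $\zeta_P$ are conjugate to each other, and $\sum_Pt_P=0$ since $\Cal(u)=0$. So the sum vanishes, and $|\psi(w({\bf h}))|\leq1+(8C_0+4)D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Homomorphisms and $\Ru$ are local. By Proposition \ref{kappa} and Lemma \ref{affine}, the kernel of $\kappa$ consists of homomorphisms. In particular $\kappa(\Ru)\neq0$. Hence, for any local $\psi$, the difference $\psi-(\kappa(\psi)/\kappa(\Ru))\Ru$ is a homomorphism.
\end{proof}

\section{Inflation of points and proof of the main theorem}\label{proof}

Fix $\phi\in Q(\G)$ and put $D=D(\phi)$. We may assume that $D>0$, and that $\phi$ is continuous as in Lemma \ref{basic}(iii). The symbol $O(\cdot)$ will hide only absolute constants, unless stated otherwise.

For $0<\lambda\leq1$, let $g_\lambda$ be the conjugate of $g$ by the homothety about the center of $I$ which multiplies areas by $\lambda$. Put
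\[ \phi^{(n)}(g)=n\int_{1-1/n}^1\phi(g_\lambda)\,d\lambda . \]
Then $\phi^{(n)}\in Q(\G)$ has defect at most $D$. Moreover $\phi^{(n)}(g_n)\to\phi(g)$ whenever $g_n\to g$ in $C^\infty$ with supports in a fixed compact set.

Let $\beta$ be a non-negative $2$-form of total mass $1/n$, supported in the disk of radius $r$ about the origin. For a configuration $y$, let $\beta_y$ be the sum of the translates of $\beta$ to the points of $y$. For $0<\varepsilon\leq1/2$ consider the area form
\[ \omega_y=\varepsilon\omega+(1-\varepsilon)\beta_y . \]
An element $g\in\G_n$ preserves $\omega_X$ if $r$ is small. Choose a diffeomorphism $\iota$ of $I$ with $\iota^*\omega_X=\omega$, and put
\[ \phi_{n,\varepsilon}(g)=\phi^{(n)}(\iota^{-1}g\,\iota). \]
By (a) this does not depend on $\iota$. It does not depend on $\beta$ either, since two choices of $\omega_X$ are related by a diffeomorphism which is supported near $X$ and commutes with $g$. Thus $\phi_{n,\varepsilon}\in Q(\G_n)$, with defect at most $D$.

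\begin{prop}\label{limit}
There are a sequence $\varepsilon_j\to0$ and an admissible $\phi_n\in Q(\HH_n)$ with $D(\phi_n)\leq D$ such that, after homomorphisms are subtracted, $\phi_{n,\varepsilon_j}$ converges to $\phi_n$ at every element of $\G_n$.
\end{prop}

\begin{proof}
Let $V$ be a disk with $V\cap X=\{x_1\}$. We first show that
\begin{equation}\label{annulus}
\text{the defect of $\phi_{n,\varepsilon}$ on $\G(V\setminus\{x_1\})$ is at most $3n^2\varepsilon D$.}
\end{equation}
After conjugation by $\iota$, two elements $g,h$ of this group are supported in an annulus of area at most $\varepsilon$ which surrounds a disk of area at least $1/(2n)$. Shrink this annulus by area factors $\lambda$ which are $3n\varepsilon$ apart. The resulting annuli can be moved by $\G$ into disjoint nested positions. Hence the sum of $\phi(g_\lambda h_\lambda)-\phi(g_\lambda)-\phi(h_\lambda)$ over such a progression of $\lambda$ has absolute value at most $D$. Integrating over the first term of the progression proves (\ref{annulus}).

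In a small disk $V_0$ about $x_1$ choose a full twist $\tau$ about $x_1$, a flow $\alpha^t$ whose Hamiltonian is $1$ near $x_1$, and a flow $\zeta^t$ in a disk not containing $x_1$ with $\Cal(\zeta^t)=t$. Let $\sigma\in\G_n$ induce a standard generator of $B_n$. If $V\supset V_0$, then by (b) the group $\G(V\setminus\{x_1\})$ is generated by $\tau$, the $\alpha^t$, the $\zeta^t$ and its own commutators. Every elementary element of $\G_n$ is conjugate in $\G_n$ into a group of this form. Furthermore, $\G_n$ is generated by elementary elements and conjugates of $\sigma$.

For $g\in\G$, let $A_g$ be the {\it action}, that is, the compactly supported function with $dA_g=g^*(\xi\,d\eta)-\xi\,d\eta$. There are four real homomorphisms on $\G_n$: the exponent sum of the braid, the sum over $X$ of the winding numbers of the derivative, the sum over $X$ of $A_g$, and $\Cal$. They show that $\sigma,\tau,\alpha^t,\zeta^t$ span a copy of $\Z^2\oplus\R^2$ in $H_1(\G_n)$. So we can subtract a homomorphism from $\phi_{n,\varepsilon}$ to get $\phi'_\varepsilon$ which vanishes on all of them. Then $\phi'_\varepsilon(g)$ is bounded in $\varepsilon$ for every $g\in\G_n$. By (\ref{annulus}), it tends to $0$ as $\varepsilon\to0$ if $g$ is elementary.

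By Lemma \ref{arcs}, we have $\limsup_{\varepsilon\to0}|\phi'_\varepsilon(k)|\leq D$ for all $k\in\G_n$ in a fixed uniform neighborhood of the identity. Therefore
\begin{equation}\label{equi}
\limsup_{\varepsilon\to0}|\phi'_\varepsilon(g')-\phi'_\varepsilon(g)|\leq2D/N
\end{equation}
whenever $g^{-N}g'^N$ lies in that neighborhood. Choose $\varepsilon_j\to0$ so that $\phi'_{\varepsilon_j}$ converges on a countable dense subset of $\G_n$. By (\ref{equi}) it converges on all of $\G_n$, and the limit extends continuously to $\HH_n$. This extension is $\phi_n$.
\end{proof}

To compare $\Gamma_n(\phi_n)$ with $\phi$, we need two lemmas. A {\it layer} is a product of finitely many elements of $\G$ with disjoint supports, called its {\it pieces}. We say that a layer is {\it $\rho$-fine on $W$} if the support of each piece has diameter less than $\rho$ and lies in the $\rho$-neighborhood of $W$.

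\begin{lemma}\label{layers}
Let $W\subset I$ be compact with area less than $a$, and let $N\geq1$. There is $\rho>0$ such that, for every $\psi\in Q(\G)$ and all layers $u_1,\dots,u_N$ which are $\rho$-fine on $W$,
\[ \Bigl|\psi(u_1\cdots u_N)-\sum_j\psi(u_j)\Bigr|\leq(3+16Na)D(\psi). \]
\end{lemma}

\begin{proof}
Take a grid of mesh $s$ so fine that the squares meeting the $s$-neighborhood of $W$ have total area less than $a$. Let $(N+2)\rho<s/2$. Color the squares $P$ periodically with four colors. The concentric open squares $P^+$ of side $2s$ are disjoint for any one color. Assign each piece to a square which its support meets. Let $v_j$ be the word obtained from $u_1\cdots u_N$ by deleting the pieces of the first $j$ colors, so that $v_4=1$.

The element $v_{j-1}v_j^{-1}$ is a product of conjugates of the pieces of color $j$ by initial subwords. For a piece assigned to $P$, this conjugate is supported in $P^+$ and involves only pieces supported in $P^+$. Hence $v_{j-1}v_j^{-1}$ is a product of commuting factors, one for each $P$ of color $j$ to which a piece is assigned. The factor for $P$ is obtained from the word $v_{j-1}v_j^{-1}$ by retaining only the pieces supported in $P^+$. It is a product of $2N$ layers in the disk $P^+\cap I$. By Lemma \ref{basic}(i), its $\psi$-value is within $16Ns^2D(\psi)$ of the sum of the values of the pieces assigned to $P$. Now sum over $P$ and $j$.
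\end{proof}

The second lemma follows from the extension lemma for rectangles of Entov, Polterovich and Py \cite{epp}, which reads as follows. Let $0<c_1<c_2<c$. Let $f$ be an area-preserving embedding of $[0,R]\times[-c_2,c_2]$ into $\Pi=[0,R]\times[-c,c]$ which is the identity near both ends. Suppose that the signed area between $[0,R]\times\{0\}$ and its image is zero. If $f$ is sufficiently $C^0$-close to the inclusion, then it agrees on $[0,R]\times[-c_1,c_1]$ with an area-preserving diffeomorphism supported in the interior of $\Pi$ and as $C^0$-close to the identity as we wish.

\begin{lemma}\label{fragment}
Let $W\subset I$ be a finite union of closed squares of a grid, and let $\rho>0$. Every $u\in\G({\rm int}\,W)$ sufficiently $C^0$-close to the identity is a product $u_0u_1u_2u_3u_4$, where $u_1,\dots,u_4$ are layers which are $\rho$-fine on $W$, and $u_0\in\G({\rm int}\,W)$ tends to the identity in $C^\infty$ as $u$ does in $C^0$.
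\end{lemma}

\begin{proof}
If both ends of a segment lie outside ${\rm int}\,W$, the signed area between the segment and its image under $u$ is the difference of the values of the action $A_u$ at the ends. Hence $A_u$ is a small constant on each component of $I\setminus{\rm int}\,W$. Let $u_0$ be the time-one map of a small linear combination of fixed functions, each equal to $1$ near one inner component and to $0$ near all other components. Choose the coefficients so that $u'=u_0^{-1}u$ has action zero outside ${\rm int}\,W$.

Choose vertical lines at spacing less than $\rho/2$ which contain no edge of the grid. Apply the extension lemma in thin rectangles of $W$ around their intersections with $W$. This writes $u'$ as a product of two $C^0$-small maps supported in $W$. Each of them is a product of maps supported in disjoint vertical strips of width less than $\rho/2$.

Cut each strip by horizontal segments at spacing less than $\rho/2$. The signed area condition holds for these automatically. Apply the extension lemma again, around those segments which meet $W$. Each of the two maps becomes a product of two layers of the required kind.
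\end{proof}

\begin{prop}\label{compare}
Let $h=[h_1,h_2]\cdots[h_{2K-1},h_{2K}]$, where the supports of the $h_i\in\G$ lie in a compact set of area less than $a$. Then
\[ \limsup_{n\to\infty}|\Gamma_n(\phi_n)(h)-\phi(h)|=O((1+Ka)D). \]
\end{prop}

\begin{proof}
{\it Step 1: a bounded integrand.}
Write the $\ell$-th letter of $h$ as $h_{i(\ell)}^{s(\ell)}$, where $1\leq\ell\leq4K$ and $s(\ell)=\pm1$. The word moves a configuration $x$ through $4K+1$ configurations. For suitable measure-preserving maps $x\mapsto y_\ell$ we have
\begin{equation}\label{word}
\gamma(h;x)=\prod_\ell\gamma(h_{i(\ell)};y_\ell)^{s(\ell)} .
\end{equation}
Each $h_i$ occurs once with each sign. So for any bounded measurable functions $R_i$,
\begin{equation}\label{cancel}
\int\sum_\ell s(\ell)R_{i(\ell)}(y_\ell)\,dx=0 .
\end{equation}
Put
\[ S(x)=\phi_n(\gamma(h;x))-\sum_\ell s(\ell)\phi_n(\gamma(h_{i(\ell)};y_\ell)). \]
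Then $|S|\leq4KD$. By Proposition \ref{bounded} and (\ref{cancel}), $\int S\,dx=\hat\Gamma_n(\phi_n)(h)$.

We will choose, in this order, a small mesh $\delta=1/q$, a large $n$, a small radius $r$ and a small $\varepsilon=\varepsilon_j$. Call a configuration $y$ {\it good} if three conditions hold. Every square of the $\delta$-grid contains $n\delta^2(1+\vartheta)$ points of $y$, with $|\vartheta|\leq n^{-1/3}$. The disks of radius $\sqrt r$ about the points of $y$ are disjoint and miss the grid lines. The chart $t_y$ is a translation on each $r$-disk about $X$.

Let $\Omega$ be the set of $x$ for which all $4K+1$ configurations are good. By Chebyshev's inequality, its measure tends to $1$ as first $r\to0$ and then $n\to\infty$.

Suppose that $y$ and $h_iy$ are good. For small $r$, we can use (a) to modify $h_i$ in the $\sqrt r$-disks about $y$, obtaining $\hat h_i$ which takes the same values on $y$ and is a translation on each $r$-disk. We make no change in disks where $h_i$ is the identity. Put $\gamma_i(y)=t_{h_iy}^{-1}\hat h_it_y\in\G_n$.

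For $x\in\Omega$, define $S_{r,\varepsilon}(x)$ like $S(x)$, using $\phi_{n,\varepsilon}$ in place of $\phi_n$, the $\gamma_i(y)$ as letters, and their product (\ref{word}) as the word. This quantity is bounded by $4KD$, and it does not change when a homomorphism is subtracted from $\phi_{n,\varepsilon}$. By Proposition \ref{limit}, it tends to $S(x)$ as first $\varepsilon=\varepsilon_j\to0$ and then $r\to0$. By dominated convergence it suffices to estimate $\int_\Omega S_{r,\varepsilon}\,dx$, uniformly in $\varepsilon$ and in small $r$. All choices depending on $y$, here and below, can be made measurably by the Jankov--von Neumann theorem \cite{kechris}.

{\it Step 2: coordinates close to the identity.}
Let $b\geq0$ be a $\delta$-periodic function of mean $1$ which vanishes near $\delta\Z$, and let $B(\xi)=\int_0^\xi(b-1)$. The vector field $(B(\xi),b(\xi)B(\eta))$ is tangent to the grid lines and has divergence $b(\xi)b(\eta)-1$. Moser's method therefore gives a diffeomorphism $\mu$ which preserves each closed square and pulls back $(\varepsilon+(1-\varepsilon)b(\xi)b(\eta))\omega$ to $\omega$.

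For good $y$, the form $\mu^*\omega_y$ equals $\omega$ near the grid lines, and its mass on each square is $\delta^2(1+O(n^{-1/3}))$. Let $\omega'_y$ be the form with the same masses obtained by adding to $\omega$ a multiple of a fixed bump form in each square. Choose $\nu_y$, supported in the open squares, with $\nu_y^*\mu^*\omega_y=\omega'_y$. We choose it so that its restriction to a square depends only on the points of $y$ in that square.

As $n\to\infty$, $\omega_y'$ tends to $\omega$ in $C^\infty$. So there are $E_y$ with $E_y^*\omega=\omega'_y$ which tend to the identity in $C^\infty$, uniformly in $y$ and $\varepsilon$, with supports in a compact set depending only on $\delta$. Put $f_y=\mu\nu_yE_y^{-1}$, so that $f_y^*\omega_y=\omega$.

We may take $\iota$ to agree with $\mu$ near $\partial I$. Then $v_y=f_y^{-1}t_y\iota$ belongs to $\G$, and
\begin{equation}\label{gauge}
g_i(y):=f_{h_iy}^{-1}\,\hat h_i\,f_y=v_{h_iy}\,\bigl(\iota^{-1}\gamma_i(y)\iota\bigr)\,v_y^{-1}\in\G .
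\end{equation}

{\it Step 3: the letters $g_i(y)$ are close to $h_i$.}
Choose a finite union $W\subset I$ of closed squares of a fixed grid, with area less than $a$, containing the supports of the $h_i$ in its interior. Write $g_i(y)=E_{h_iy}kE_y^{-1}$, where
\[ k=\nu_{h_iy}^{-1}\,\mu^{-1}\,\hat h_i\,\mu\,\nu_y . \]
The map $k$ carries $\omega'_y$ to $\omega'_{h_iy}$. It is the identity on every $\delta$-square which misses the supports of $h_i$ and $\hat h_i$. So for small $\delta$ it is supported in a fixed compact subset of ${\rm int}\,W$. Its $C^0$-distance from $h_i$ is at most a constant times $\delta$, where the constant depends only on $h_i$.

In particular, $\omega'_y$ and $\omega'_{h_iy}$ have equal masses on each component of ${\rm int}\,W$. By Moser's theorem there is $\tilde h_i$, supported in ${\rm int}\,W$, which carries $\omega'_y$ to $\omega'_{h_iy}$ and tends to $h_i$ in $C^\infty$ as $n\to\infty$. Then
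\[ g_i(y)=\bigl(E_{h_iy}\tilde h_iE_y^{-1}\bigr)\bigl(E_y\tilde h_i^{-1}kE_y^{-1}\bigr). \]
The first factor lies in $\G$ and tends to $h_i$ in $C^\infty$ as $n\to\infty$. The second lies in $\G({\rm int}\,W)$ and is $C^0$-small when $\delta$ is small and $n$ is large. Applying Lemma \ref{fragment} to it, and absorbing $u_0$ into the first factor, we get
\begin{equation}\label{letter}
g_i(y)=h'_i(y)\,u_{i,1}(y)\,u_{i,2}(y)\,u_{i,3}(y)\,u_{i,4}(y).
\end{equation}
By taking first $\delta$ small and then $n$ large, we make $h_i'(y)$ as $C^\infty$-close to $h_i$ as we wish, and the four layers as fine on $W$ as we wish. This is uniform in $y$, $r$ and $\varepsilon$.

{\it Step 4: the estimate.}
Let $x\in\Omega$, and substitute (\ref{letter}) in $g=\prod_\ell g_{i(\ell)}(y_\ell)^{s(\ell)}$. Move the letters $h'_i(y)^{\pm1}$ to the left. Then $g$ becomes the word in these letters, followed by $16K$ layers. Each layer is the conjugate of some $u_{i,m}(y)^{\pm1}$ by a subword in the $h_i'(y)$.

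These subwords are $C^1$-close to words in the $h_i$, which preserve $W$. So by Step 3 we may assume that the $16K$ layers are as fine on $W$ as Lemma \ref{layers} requires. By continuity of $\phi$, we may also assume that the value of $\phi^{(n)}$ on the word in the $h_i'(y)$ is within $D$ of $\phi(h)$, and that $|\phi^{(n)}(h'_i(y))-\phi(h_i)|\leq D$. Put $\lambda_i(y)=\sum_m\phi^{(n)}(u_{i,m}(y))$. Then
\begin{align*}
\phi^{(n)}(g)&=\phi(h)+\sum_\ell s(\ell)\lambda_{i(\ell)}(y_\ell)+O((1+Ka)D),\\
\phi^{(n)}(g_i(y))&=\phi(h_i)+\lambda_i(y)+O(D).
\end{align*}
Define
\[ R_i(y)=\phi(h_i)+\lambda_i(y)-\phi^{(n)}(v_{h_iy})+\phi^{(n)}(v_y)-\phi_{n,\varepsilon}(\gamma_i(y)) \]
if $y$ and $h_iy$ are good, and $R_i(y)=0$ otherwise. By (\ref{gauge}) and the second estimate, $R_i=O(D)$.

By (\ref{gauge}) again, the value of $\phi_{n,\varepsilon}$ on the product of the $\gamma_{i(\ell)}(y_\ell)^{s(\ell)}$ is $\phi^{(n)}(v_{hx}^{-1}gv_x)$. In $\sum_\ell s(\ell)R_{i(\ell)}(y_\ell)$ the terms $\phi(h_i)$ cancel, and the terms in $v$ telescope to $\phi^{(n)}(v_x)-\phi^{(n)}(v_{hx})$. Hence the first estimate gives
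\[ S_{r,\varepsilon}(x)=\phi(h)+\sum_\ell s(\ell)R_{i(\ell)}(y_\ell)+O((1+Ka)D)\qquad(x\in\Omega). \]
Integrate over $\Omega$ and use (\ref{cancel}). The complement of $\Omega$ contributes $O(KD)$ times its measure, which tends to $0$. Since $|\Gamma_n(\phi_n)-\hat\Gamma_n(\phi_n)|\leq D$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The quasi-morphisms $\Gamma_n(\phi_n)$ have defect at most $2D$. Fix a free ultrafilter, let $\Theta\in Q(\G)$ be their limit in the sense of (d), and put $\psi=\phi-\Theta$.

Let $U$ be an open set of area less than $a$, and let $g,g'\in\G(U)$. Proposition \ref{compare}, applied to $h=[g,g']^K$, gives
\[ K|\psi([g,g'])|=O((1+Ka)D). \]
Letting $K\to\infty$ and using (c), we see that the defect of $\psi$ on $\G(U)$ is $O(aD)$. So $\psi$ is local. By Theorem \ref{local}, there is $\kappa\in\R$ such that $\phi=\Theta+\kappa\Ru$ on $\Ker(\Cal)$.

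Choose $g_0\in\Ker(\Cal)$ with $\Ru(g_0)\neq0$, and define $\kappa_n$ by
\[ \phi(g_0)=\Gamma_n(\phi_n)(g_0)+\kappa_n\Ru(g_0). \]
As $g_0$ is a product of commutators, this sequence is bounded. It tends to $\kappa$ along the ultrafilter. Thus, for $g\in\Ker(\Cal)$, the sequence $\Gamma_n(\phi_n)(g)+\kappa_n\Ru(g)$ tends to $\phi(g)$ along every free ultrafilter. Hence it converges to $\phi(g)$.
\end{proof}

\begin{remark}\label{open}
If $\phi_n$ vanishes on the kernel of $\HH_n\to B_n$, then it comes from $B_n$, and $\Gamma_n(\phi_n)$ lies in the image of the map in Theorem \ref{ishida}. If this holds for infinitely many $n$, then on $\Ker(\Cal)$ the quasi-morphism $\phi$ is a limit of braid quasi-morphisms and multiples of $\Ru$. Our construction only guarantees that $\phi_n$ vanishes on elementary elements. Whether the quasi-morphisms coming from $B_n$ suffice for every $\phi$ is not decided here.
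\end{remark}

\end{document}
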